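# A counterexample to the strong Strominger–Yau–Zaslow conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a polarized maximal degeneration of Calabi–Yau threefolds with holonomy SU(3) in which Ricci-flat members arbitrarily close to the limit have no special Lagrangian fibration in the class of the vanishing torus. The fibration is only assumed continuous, and its fibres may be singular, reducible or multiple. The obstruction is stable under small deformations of the complex structure and the Kähler class.

## 1. Introduction

By McLean's theorem [Mc], the starting point of Merkulov's paper [Me], a special Lagrangian (SL) 3-torus moves in a three-dimensional family. The conjecture of Strominger, Yau and Zaslow [SYZ], which motivates [Me], predicts that near a large complex structure limit such a family and its singular limits fibre the whole manifold.

As in [Li1], a large complex structure limit is a polarized algebraic degeneration with maximally unipotent monodromy. The fibres should lie in the class $F$ of the vanishing torus, which spans the lowest piece $W_0$ of the monodromy weight filtration [Gr].

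**Previous results.** The *weak* conjecture asks for a fibration of an open set carrying almost all the volume. Li [Li2] proved it in general, using work of Blum and Liu [BL].

The *strong* conjecture asks for a global fibration. Its main evidence comes from flat and hyperkähler manifolds. Joyce [Jo1] argued that for threefolds the fibration should generically be only piecewise smooth. Li [Li1, §2] notes that no known argument prevents the tori from intersecting. Yuan [Yu] obtained non-existence for an incomplete Kähler metric on $(\mathbb C^*)^2$ that is not Ricci-flat. To my knowledge, the strong conjecture for compact Ricci-flat manifolds has remained open.

**Definition.** Normalize the holomorphic volume form so that $\int_F\Omega>0$. An *SL cycle* is an integral 3-cycle calibrated by $\operatorname{Re}\Omega$. An *SL fibration of class $F$* is a continuous surjection onto a Hausdorff space, each of whose fibres is the support of an SL cycle of class $F$.

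By compactness of calibrated cycles, this includes every continuous open surjection whose fibres over a dense set are SL tori of class $F$.

**Theorem 1.** *There is a polarized algebraic one-parameter family of simply connected Calabi–Yau threefolds with holonomy SU(3), with a maximally unipotent boundary point and a ray $T\mapsto X_T$ running into it, such that the following holds for all large $T$.*

*The threefold $X_T$, with the Ricci-flat metric in the polarization class, has no SL fibration in the class $F$ of the vanishing torus. The same is true for every complex structure and Kähler class in a neighbourhood of those of $X_T$.*

The theorem concerns the class $F$ predicted by mirror symmetry. It says nothing about other homology classes, or about whether mutually intersecting SL cycles sweep out $X_T$.

**Idea.** We smooth a flat orbifold whose singular curves run in two perpendicular directions, at the two ends of a long neck. Near one end, the fibres have a long tail on which two of their three moduli decay at rate 2. The other end excites a mode that decays only at rate 1, and whose amplitude depends on one of those two moduli. Deep in the tail this mode dominates and forces two fibres to cross.

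The metric is a generalized Kummer construction, as in [Jo2]. The blow-up to multivalued functions follows Almgren's idea [Al]; for two-valued harmonic forms in SL geometry see [Do, He]. Lemma 5 is an SL analogue of the height bound in [DMS].

We use the compactness, monotonicity, constancy and Allard theorems [Si], and the Sobolev and mean value inequalities of [MS]. We also use Almgren's theorem [Al] that the singular set of an area-minimizing integral 3-cycle has Hausdorff dimension at most 1.

## 2. The threefolds and their metrics

We choose $d$ large, then $\theta$ small, then $R$ large, and finally $T$ large. Put $K=5R$ and $a=K+d$. Choose $K'\in[4,4+\pi)$ so that $\ell=K+2d+K'$ lies in $\pi\mathbb Z$.

### The orbifold

Let
$$E_j=\mathbb C/\ell_j(\mathbb Z+iT\mathbb Z),\qquad(\ell_1,\ell_2,\ell_3)=(4\ell,\pi/2,2\pi),$$
with coordinates $z_j=x_j+iy_j$. Put $\omega_0=\sum dx_j\wedge dy_j$ and $\Omega_0=dz_1\wedge dz_2\wedge dz_3$. Let $\Gamma\cong(\mathbb Z/2)^2$ be generated by
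$$\alpha(z)=(-z_1,-z_2,z_3),\qquad\beta(z)=(2\ell-z_1,z_2,-z_3).$$

We use the fundamental domain $0\le x_1\le\ell$ for $X_0=(E_1\times E_2\times E_3)/\Gamma$. The element $\alpha\beta$ acts freely. There are sixteen disjoint curves of $A_1$ singularities, eight at the *left end* $x_1=0$ and eight at the *right end* $x_1=\ell$. A generic torus $\{y=b\}$ appears in the fundamental domain as four sheets $y=\gamma b$, $\gamma\in\Gamma$. Its class is $F$.

Let $2\pi/k$ be the period of $x_2$, so $k=4$. The substitution
$$(z_1,z_2,z_3)\mapsto(\ell-z_1,z_3,z_2)$$
preserves $(\omega_0,\Omega_0)$ and exchanges the ends. *Everything said about the left end in §§2–5 applies to the right end, with $(k,K,a)$ replaced by $(1,K',K'+d)$.*

At the left end put
$$w=x_1+ix_2,\quad u=y_1-iy_2,\quad h=y_3,\qquad Q(w)=e^{kK}\,\frac{\cosh kw+2}{2\sinh^2kw}.\tag{1}$$
At each pole $w_0\in\{0,i\pi/k\}$, the principal part of $Q$ is $m^2/v^2$, where $v=w-w_0$ and $m>0$. Assign this $m$ to the singular curve $\{w=w_0,\ u=0\}$, and assign $m=1$ to the other six left curves. For $x_1>0$, $Q$ is a power series in $e^{-kw}$ with leading term $e^{-k(w-K)}$.

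### The model

Let $\delta^2=1/(j(iT)\mathcal E_4(iT))\sim e^{-2\pi T}$, where $j$ is the modular invariant and $\mathcal E_4$ is the Eisenstein series of weight 4.

The quadric $\zeta^2=p_1p_2+m^2\delta^2$ carries the Eguchi–Hanson structure $(\omega_S,\Phi+i\Psi)$, where $\Phi+i\Psi=dp_1\wedge dp_2/4\zeta$. Let $r$ be a radius function, comparable to $\sqrt\delta$ on the core. We use the following standard facts [Kr, Jo2]. The error estimates also hold, with the natural weights, for derivatives.

- Outside the core, the quadric is identified with a subset of $\mathbb C^2/\pm1$. There $(p_1,p_2,\zeta)$ and the Kähler potential differ from $(z_1^2,z_2^2,z_1z_2)$ and the flat potential by $O(\delta^2r^{-2})$.
- The forms $\omega_S$ and $\Phi$ are exact, and $\Phi$ has a primitive of size $O(r)$. Both $H^2$ and $H^2_c$ are spanned by a closed form $\sigma$ supported in the core.
- Let $J$ be the complex structure with Kähler form $\Phi$ and holomorphic form $\Theta=\omega_S-i\Psi$. In flat space $\Theta=dw\wedge du$. The isometric circle action rotating $\omega_S$ into $\Phi$ gives $J$-holomorphic functions $(V,U,Z)=(v^2,u^2,uv)+O(\delta^2r^{-2})$. Their gradients are $O(r)$, and
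$$Z^2-UV=m^2\delta^2,\qquad dV\wedge dU=4Z\,\Theta.$$

Replace the tube of radius $1/10$ about each singular curve by the corresponding piece of Eguchi–Hanson space times that curve. Call the resulting manifold $M$. Cutting off primitives on $1/20<r<1/10$ gives closed forms $(\hat\omega,\hat\Omega)$ that are flat outside the tubes. Set $r=1/10$ outside the tubes.

The region $\{x_1\le a\}$ of $M$ is a product $S\times E_3$, on which
$$\hat\omega=\omega_S+dx_3\wedge dh,\qquad\hat\Omega=(\Phi+i\Psi)\wedge dz_3.$$
Write $\|\cdot\|$ for the supremum of the scale-invariant $C^{4,1/2}$ norms on balls of radius a small multiple of $r$.

### The algebraic family

The curves $C_j=E_j/\Gamma$ are projective lines. For $j=2,3$, the surface $(E_1\times E_j)/\Gamma$ is a double cover of $C_1\times C_j$ branched along six lines of total bidegree $(2,4)$. The orbifold $X_0$ is the fibre product of these two surfaces over $C_1$.

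Let $\wp_1,\wp_2,\wp_3$ be the Weierstrass functions of $E_1/\langle2\ell\rangle,E_2,E_3$. Put
$$G_j=\sum m^2\,\wp_1(z_1-c_1)\,\wp_j(z_j-c_j),$$
summing over the eight nodes $(c_1,c_j)$ of the branch curve. This is a rational function on $C_1\times C_j$ whose polar divisor is the branch curve. Let $S_j$ be the double cover branched along $1+\delta^2G_j=0$, and define
$$X_T=S_2\times_{C_1}S_3.$$

Since $\delta^2G_j$ has modular weight zero, $X_T$ is the member at $iT$ of an algebraic family over an open part of a modular curve. The flat areas of the $C_j$ have fixed rational ratios. So the flat Kähler class, pulled back from $C_1\times C_2\times C_3$, is a multiple of a fixed polarization.

**Proposition 2.** *For large $T$, $X_T$ is smooth. There is a diffeomorphism $X_T\cong M$ under which the Calabi–Yau structure in this Kähler class satisfies*
$$\|\omega-\hat\omega\|+\|\Omega-\hat\Omega\|=O(T\delta^{3/2}).$$

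*Proof.* Cover $C_1\times C_2\times C_3$ by polydiscs of fixed size and bounded overlap. Use the coordinate $p_j=(z_j-c_j)^2$ on a disc centred at a branch point, and $p_j=z_j-c_j$ on a disc containing none.

Over a polydisc, $S_j$ has equation $\zeta_j^2=\Pi_j+\delta^2g_j$. Here $\Pi_j\in\{1,p_1,p_j,p_1p_j\}$, and $g_j$ is holomorphic and bounded uniformly in $T$. At most one of $\Pi_2,\Pi_3$ involves $p_1$.

If neither $\Pi_j$ equals $p_1p_j$, the implicit function theorem gives holomorphic coordinates on $X_T$ that are $O(\delta^2)$ perturbations of the flat ones. If $\Pi_j=p_1p_j$, then $g_j(0)=m^2$. The holomorphic Morse lemma then gives a coordinate change of size $O(\delta^2)$ identifying this part of $X_T$ with a piece of the quadric times a disc.

Thus $X_T$ is smooth. In these charts its residue volume form is the standard one times $1+O(\delta^2)$, and its transition maps are $O(\delta^2)$ perturbations of those of $M$. Patching the chart identifications gives the diffeomorphism.

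The flat potentials $\frac12\sum|z_j-c_j|^2$ descend to the polydiscs, where their differences are uniformly bounded pluriharmonic functions. On each chart of $X_T$ take the flat potential, or the Eguchi–Hanson potential plus a flat one. The differences on overlaps equal the previous pluriharmonic functions up to $O(\delta^2)$. Removing these errors with a partition of unity gives a Kähler form $\omega'$ in the required class, with
$$\|\omega'-\hat\omega\|+\|\Omega-\hat\Omega\|=O(\delta^2).$$

Its diameter is $O(T)$, and its Ricci curvature is $O(\delta^2r^{-2})=O(\delta)$. On a closed manifold with diameter at most $D$ and $\mathrm{Ric}\ge-D^{-2}$,
$$\sup|\nabla\varphi|\le CD\sup|\Delta\varphi|,$$
where $C$ depends only on the dimension. This follows by integrating the gradient and Harnack estimates for the heat semigroup [LY]. Schauder estimates at scale $r$ now give
$$\|i\partial\bar\partial\varphi\|\le CT\delta^{-1/2}\|\Delta\varphi\|.$$

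Normalize $\Omega$ by a constant $1+O(\delta^2)$. The Monge–Ampère equation for $\omega'+i\partial\bar\partial\varphi$ reads $\Delta\varphi=f+\mathcal N(i\partial\bar\partial\varphi)$. Both terms on the right have mean zero, $\|f\|=O(\delta^2)$, and $\mathcal N$ is at least quadratic. Since $T^2\delta\to0$, this equation defines a contraction on a ball $\|\Delta\varphi\|\le C\delta^2$. ∎

The surfaces $S_j$ are rational elliptic, so $X_T$ is one of Schoen's simply connected Calabi–Yau threefolds [Sc]. Its holonomy is therefore SU(3).

Average the tori $\{y=b\}$ over a ball of radius comparable to $T$ that avoids the tubes. This gives a Poincaré dual of $F$ with squared $L^2$ norm $O(T^{-3})$. By Schmid's norm estimate [Sm, Theorem 6.6], a class in $W_j\setminus W_{j-1}$ has squared Hodge norm comparable to $T^{j-3}$. Hence $F$ spans $W_0$, and the degeneration is maximally unipotent.

Calabi–Yau structures depend continuously on the complex structure and the Kähler class. So Theorem 1 follows from Proposition 2 and the next theorem.

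**Theorem 3.** *For suitable $d,R$ and all large $T$, no Calabi–Yau structure on $M$ satisfying $\int_F\Omega>0$ and*
$$\|\omega-\hat\omega\|+\|\Omega-\hat\Omega\|\le\kappa:=\delta^{5/4}\tag{2}$$
*has an SL fibration of class $F$.*

Assume (2) from now on. SL cycles of class $F$ have mass bounded independently of $T$. In §§3–4, implied constants are independent of $T$ but may depend on $d,\theta,K$.

## 3. Calibration identities and separation

On an SL current, $\nabla$ denotes the tangential gradient. Functions are integrated against the mass measure, and a 3-form is identified with its value on the tangent plane.

For any function $f$ one has $df\wedge\iota_{\operatorname{grad}f}\operatorname{Re}\Omega=|\nabla f|^2$. On $\{x_1\le a\}$ this gives
$$-dh\wedge\Psi=|\nabla h|^2+O(\kappa|\nabla h|),\qquad\Phi\wedge dx_3=1-|\nabla h|^2+O(\kappa).\tag{3}$$

A Lagrangian plane contains a unit vector within $O(|\nabla h|+\kappa)$ of $\partial_{x_3}$. In a product, the SL planes containing $\partial_{x_3}$ are the sums of $\mathbb R\partial_{x_3}$ and a $J$-complex line. Hence:

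**(P)** *The tangent plane is within $O(|\nabla h|+\kappa)$ of such a sum.*

Now work at a fixed distance from the singular curves, where $\Delta y_i=O(\kappa)$ on an SL current. Suppose its mass is bounded and $|y|=O(B)$, with $\kappa\ll B\to0$. Caccioppoli's inequality gives $\int|\nabla y|^2=O(B^2)$ locally. Also, on the current,
$$dx_1\wedge dx_2\wedge dx_3=1+O(|\nabla y|^2+\kappa),\quad\omega_0=O(\kappa),\quad\sum dy_i\wedge *dx_i=O(|\nabla y|^2+\kappa),\tag{4}$$
where $*$ is the Hodge star in $x$. Allard's theorem and elliptic estimates give:

**(G)** *If such a current has degree one over the $x$-variables, it is locally a graph. The forms $B^{-1}\sum y_i\,dx_i$ subconverge in $C^2$ to a closed and coclosed form.*

**Lemma 4.** *Let $T$ be large. Let $L$ be an SL cycle of class $F$ that is a sum of graphs with $|y|\le3$ over $|x_1-a|\le1$, and let $L^-$ be its part in $\{x_1\le a\}$. Then $(y_1,y_2)$ is bounded on $\operatorname{spt}L^-$ independently of $T$. Moreover, $h(\operatorname{spt}L^-)$ lies within $\delta^{9/8}$ of $h(\operatorname{spt}\partial L^-)$.*

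*Proof.* By monotonicity, boundedly many unit balls cover the part of $\operatorname{spt}L^-$ outside the tubes. Project them to the $(y_1,y_2)$-torus modulo $\pm1$. Add discs of radius 4 about the four cone points, and merge discs that meet. We obtain disjoint discs of bounded radius, each centred at a cone point or containing none.

Let $D\subset S$ be the preimage of one disc, and let $P$ be the part of $L^-$ in $D\times E_3$. The group $H^2(D;\mathbb R)$ is spanned by the forms $\sigma$ of the tubes in $D$. The form $\Phi$ has a bounded primitive on $D$. Applying Stokes' theorem to $f^2\Phi\wedge dx_3$ and using (3), we get
$$\int_Pf^2\lesssim\int_{\partial P}f^2+\int_P|\nabla f|^2+\int_Pf^2|\nabla h|^2.\tag{5}$$

Let $\varphi\ge0$ be a function of $h$ that vanishes near $\partial P$. Each closed form $\varphi\,dh\wedge\sigma$ has integral zero over $P$, because it is supported in a tube and $[L]=F$. Since $\Psi$ is cohomologous on $D$ to a combination of the $\sigma$'s, we have $\int_P\varphi\,dh\wedge\Psi=0$. By (3),
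$$\int_P\varphi|\nabla h|^2\lesssim\kappa^2\int_P\varphi.$$

Suppose $\operatorname{spt}P$ contains a point at a level $h_0$ farther than $\epsilon=\delta^{9/8}$ from $h(\operatorname{spt}\partial P)$. Consider nested slabs about $h_0$, with half-widths decreasing from $\epsilon$ to $\epsilon/2$ in twenty equal steps. Apply the last inequality and (5) to cutoffs $f(h)$. At each step the mass drops by a factor $C\kappa^2/\epsilon^2=C\delta^{1/4}$, so the smallest slab has mass $O(\delta^5)$.

But $\epsilon\ll\sqrt\delta$, so monotonicity gives that slab mass at least $c\epsilon^3=c\delta^{27/8}$. This is a contradiction. In particular $P=0$ whenever $\partial P=0$, so only the disc about the origin occurs. ∎

Let $D$ now correspond to the disc about the origin. We record two facts about $D\times\{|h|\le4\}$.

First, $\operatorname{Re}\hat\Omega$ is exact there. By (2), this region contains no nonzero SL cycle.

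Second, $\omega_S$ has a primitive on $D$ equal to $-y_1dx_1-y_2dx_2$ outside the tubes. Also $\omega_S\wedge dx_3=O(\kappa)$ on SL currents. So an SL current $P$ of bounded mass in this region, with boundary in $\{x_1=a\}$, satisfies
$$\int_{\partial P}y_2\,dx_2\wedge dx_3=O(\kappa).\tag{6}$$

**Lemma 5.** *Let $L$ be an SL current without boundary over an $x$-ball of radius $\rho$, outside the tubes. Suppose $|y|\le\Lambda B$ on $L$, with $\kappa\le B\le1$. Put $f=n\cdot y/B$ for a unit vector $n$. There is $c(\rho,\Lambda)>0$ such that, if $\{|f|<1\}$ has mass less than $c(\rho,\Lambda)$, then $\operatorname{spt}L$ misses $\{|f|<1/2\}$ over the concentric ball of radius $\rho/2$.*

*Proof.* We have $\iota_{n\cdot\partial_y}\operatorname{Re}\Omega_0=d\psi$ with $|\psi|\le C|y|$. Thus $B|\nabla f|^2=df\wedge d\psi+O(\kappa|\nabla f|)$. Multiply by $\chi_1(x)^2\chi_2(f)^2$, where the $\chi_i$ are cutoffs, and integrate by parts. The derivative of $\chi_2$ drops out because $df\wedge df=0$. Therefore
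$$\int\chi_1^2\chi_2^2|\nabla f|^2\le C_\Lambda\int\chi_2^2\,(\chi_1^2+|\nabla\chi_1|^2).$$

Let $M_i$ be the mass of $\{|f|<\frac12(1+2^{-i})\}$ over the ball of radius $\frac\rho2(1+2^{-i})$. This estimate and the Sobolev inequality give $M_{i+2}^{1/3}\le C16^iM_i$. If $M_0$ is small, then $M_i\to0$. ∎

## 4. Good cycles and their blow-ups

Consider the connected parameter set
$$\mathcal P=\{(B,b):\ \delta/\sqrt\theta\le B\le1,\ \ b\in[0,1]\times\{1\}\times[0.9,1.1]\}.$$
Let $q(B,b)$ be the point $x=(a,0,0)$, $y=Bb$. An SL cycle $L$ of class $F$ through $q(B,b)$ is *good* if it satisfies conditions (i) and (ii) below.

**(i)** Over $|x_1-a|\le1$ it is a sum of four graphs $y=By^\gamma(x)$, $\gamma\in\Gamma$, with $|y^\gamma-\gamma b|\le\theta$.

Given (i), Lemma 4 splits $L^-$ into two *pieces* according to the sign of $y_3$. They join the pairs of sheets $\{1,\alpha\}$ and $\{\beta,\alpha\beta\}$. Likewise, two right pieces join $\{1,\beta\}$ and $\{\alpha,\alpha\beta\}$.

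**(ii)** For each left piece $P$ and each left tube, $\int_P\sigma\wedge dx_3=0$. The corresponding condition holds on the right.

The ranges of $h$ on the two boundary tori of a piece come within $3\delta^{9/8}$ of each other. Otherwise Lemma 4 would split the piece again, contradicting (6).

A *blow-up sequence* is a sequence of good cycles with $T\to\infty$, $B\to0$, $b$ convergent and $\delta/B\to\lambda$. Thus $\lambda^2\le\theta$. We pass to subsequences freely, and keep the notation $b,y^\gamma$ for the limits.

**Lemma 6.** *Let $P$ be a left piece in a blow-up sequence, lifted $\alpha$-invariantly to $|x_1|\le a$. Rescale $y$ by $1/B$. Away from the axes $w\in\{0,i\pi/k\}$, the mass measures converge to the graph measure of a locally bounded two-valued map $\{y',y''\}$. Put*
$$s_1=u'+u'',\quad s_2=u'^2+u''^2,\quad W=|u'|^2+|u''|^2,\quad\eta=\tfrac12(y'+y''),$$
*and let $\langle\cdot\rangle$ denote the mean over $x_3$. There is a function $g\ge0$ such that the following hold, with $C$ absolute.*

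**(a)** $\|g\|_{L^2}\le C\max_{x_1=a}(|\nabla h'|+|\nabla h''|)$.

**(b)** *Off the axes, $|\partial_3s_1|\le Cg$ and $|\partial_3s_2|+|\partial_{\bar w}s_2|\le CW^{1/2}g$.*

**(c)** *Off the axes, $\eta$ is closed and coclosed. The function $\langle s_1\rangle$ extends to an odd holomorphic function on the cylinder $|x_1|\le a$.*

**(d)** *The function $|\sinh kw|^2W$ is integrable. As a function of $t=\cosh kw$, the difference $\langle s_2\rangle-2\lambda^2Q$ has integrable distributional $\bar\partial$-derivative, including across $t=\pm1$.*

**(e)** *The mean of $\operatorname{Im}s_2$ over $(x_2,x_3)$ is independent of $x_1\in(0,a]$.*

*Proof.* **Step 1: energy.** By (3) and Stokes' theorem, $\int_P|\nabla h|^2=-\int_{\partial P}h\Psi+o(B^2)=O(B^2)$. In the rescaled limit, each boundary torus contributes $\pm\int h\,\partial_3y_1$. We may subtract a constant from $h$ in this integral, and $\partial_3y_1=\partial_1h$. So the limit of $B^{-2}\int_P|\nabla h|^2$ is bounded by the square of the right side of (a).

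Push the measures $B^{-2}|\nabla h|^2$ forward to the $x$-variables. Let $g^2$ be the density of the absolutely continuous part of their limit. This proves (a).

**Step 2: height.** Let $G=u\sinh kw$ outside the tubes. Inside a tube let $G=Z\,\sinh(kw)/v$, regarding the second factor as a holomorphic function of $V$. These definitions agree to $O(\delta^2)$ on the transition annulus, where we interpolate.

Then $G$ has bounded ambient gradient and is $J$-holomorphic up to $O(\kappa)$. By (P),
$$|\nabla G|^2\le2i\,dG\wedge d\bar G\wedge dx_3+O(|\nabla h|^2+\kappa^2).$$
Stokes' theorem and (5) give
$$\int_P(|\nabla G|^2+|G|^2)=O(B^2).\tag{7}$$
By the mean value inequality, $|u|=O(B)$ over compact sets disjoint from the axes. Also $|h|=O(B)$ by Lemma 4.

Any unrescaled limit of $P$ is supported in $\{h=0,\ u\sinh kw=0\}$. Its part in $\{v=h=0,\ u\ne0\}$ has bounded support, and so vanishes by the constancy theorem. Thus $u\to0$ uniformly on $\operatorname{spt}P\cap\{r\ge\rho\}$ for each $\rho>0$.

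**Step 3: the limit off the axes.** The current $P$ has degree two. By (4), its slices by $x$ consist of two positive points, except over a set of measure $o(1)$ which carries mass $o(1)$.

For a polynomial $\varphi$, the sum of $\varphi(y/B)$ over the slice is locally bounded in BV. This follows from Stokes' theorem and $\int|\nabla y|=O(B)$, as in [JS]. BV compactness gives the two-valued limit.

By (P), both $du\wedge dx_1\wedge dx_2$ and $du\wedge dw\wedge dx_3$ are $O(|\nabla h|+\kappa)$. Multiply by $1$ or $u$, integrate against a test function of $x$, and apply Cauchy–Schwarz. This gives (b).

The last two relations in (4) show that $\eta$ is closed and coclosed. Hence $\langle s_1\rangle$ is holomorphic off the poles. It is odd by $\alpha$-invariance.

For (e), put $\Xi=y_2\sum y_i*dx_i-\frac12|y|^2*dx_2$. Then
$$d\Xi=y_2\sum dy_i\wedge*dx_i+\sum y_i\,(dy_2\wedge*dx_i-dy_i\wedge*dx_2).$$
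Each nonzero bracket has the form $\pm\omega_0\wedge dx_l$, so $\int|d\Xi|=o(B^2)$ locally. Testing against functions of $x_1$ shows that the mean of $y_1'y_2'+y_1''y_2''=-\frac12\operatorname{Im}s_2$ is constant.

**Step 4: the axes.** By (7), $|\sinh kw|^2W$ is integrable. So $\langle s_1\rangle$ has at most simple poles.

Near a tube write $\Theta=c\,\sigma+d\psi$, with $\psi=-u\,dw$ outside the tube. On $P$ we have $\Theta\wedge dx_3=i\,d(h\Phi)+O(\kappa)$. Integrate against a cutoff $\chi(|v|)$ equal to 1 on the tube, and use (ii). Since $dx_1\wedge dx_2\wedge d\chi=0$, we obtain
$$\int_Pu\,d\chi\wedge dw\wedge dx_3=O(\kappa+B^3).$$
So the residue vanishes, which proves (c).

Next, apply the proof of (5) to $|Z|$ times a cutoff supported in $\{r<2\rho\}$. Using the primitive of $\Phi$ of size $O(r)$, we get
$$\int_{P\cap\{r<\rho\}}|Z|^2\lesssim\rho^2B^2+\int_{P\cap\{\rho<r<2\rho\}}|Z|^2.$$
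Since $|v|^2W$ is integrable, it follows that
$$\lim_{\rho\to0}\ \limsup\ B^{-2}\int_{P\cap\{r<\rho\}}|Z|^2=0.\tag{8}$$

Let $\chi_\rho(V)$ equal 1 near zero and be supported in $|V|<\rho^2/2$. Stokes' theorem and (P) give
$$\Big|\int_PU\,d\chi_\rho\wedge dV\wedge dx_3\Big|\lesssim\int_{P\cap\{r<\rho\}}|Z|\,(|\nabla h|+\kappa).$$
On the support of $d\chi_\rho$, the function $B^{-2}U=B^{-2}(Z^2-m^2\delta^2)/V$ converges, in the rescaled variables, to $u^2-\lambda^2m^2/v^2$. So (8) implies
$$\int(\langle s_2\rangle-2\lambda^2Q)\,\bar\partial\chi_\rho\wedge dV\longrightarrow0\qquad(\rho\to0).$$

By (b), $\langle s_2\rangle-2\lambda^2Q$ and its $\bar\partial$-derivative are integrable on the punctured $V$-disc. Its distributional derivative can therefore contain at most an additional point mass at zero. The last limit excludes that mass, proving (d). ∎

## 5. Estimates independent of the length of the tail

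In this section all constants are absolute. In particular, they do not depend on $K$ or $d$.

For the limit of a blow-up sequence, put
$$\theta'=\max_\gamma\sup_{|x_1-a|<1}|y^\gamma-\gamma b|,\qquad\tau=\theta'+\lambda^2\le2\theta.$$
For a given piece, let $\pm\sqrt c$ be the values of $u$ on the two corresponding constant sheets $\gamma b$. Then $|c|\le3$ and $|\operatorname{Im}\sqrt c|\ge0.9$. Set
$$\Sigma=\langle s_2\rangle-2\lambda^2Q-2c.$$

We have $\|g\|_{L^2}\lesssim\tau$, and $|\Sigma|\lesssim\tau$ on $x_1=a$. The maximum principle gives $|\langle s_1\rangle|\lesssim\tau$ everywhere. By Lemma 6(b),
$$|s_1-\langle s_1\rangle|\lesssim\langle g\rangle,\qquad|s_2-\langle s_2\rangle|\lesssim\langle W^{1/2}g\rangle.\tag{9}$$
Since $W\le|s_1|^2+|s_2|$, this implies
$$\langle W\rangle\lesssim1+|\Sigma|+\lambda^2|Q|+\langle g^2\rangle.\tag{10}$$

**Lemma 7.** *Let $\varrho(w)$ be the minimum of 1 and the distance to the poles, and let $\mu=\exp(-\frac{3k}4(K-x_1)_+)$. Integrating over $0<x_1<a$,*
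$$I_1:=\int|\Sigma|\,\varrho^2\mu\lesssim d^2\tau,\qquad I_2:=\int W\varrho^2\mu^2\lesssim d^2.$$

*Proof.* Both integrals are finite by Lemma 6(d). Since $\int|Q|\varrho^2\mu^2\lesssim1$, (10) gives $I_2\lesssim d+I_1$.

By Lemma 6(d), the Cauchy–Pompeiu formula applies to $\Sigma$ in the variable $t=\cosh kw$. In the variable $w$, its kernel is
$$\mathcal K(w,\tilde w)=\frac{k\sinh k\tilde w}{\cosh kw-\cosh k\tilde w}.$$
We claim that
$$\int|\mathcal K(w,\tilde w)|\,\varrho(w)^2\mu(w)\,dx_1dx_2\lesssim d\,\varrho(\tilde w)\mu(\tilde w).$$
There are three ranges.

- If $x_1>\tilde x_1+1$, the kernel is $O(\varrho(\tilde w)e^{-k(x_1-\tilde x_1)})$, while $\mu$ grows at rate at most $3k/4$.
- If $x_1<\tilde x_1-1$, the kernel is bounded, $\varrho(\tilde w)=1$, and $\int_0^{\tilde x_1}\mu\lesssim d\,\mu(\tilde w)$.
- In the remaining range the Cauchy singularity is integrable. Near the poles one checks this in the variable $t$, whose area element is comparable to $\varrho^2dx_1dx_2$.

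This proves the claim. Together with Lemma 6(b), it gives
$$I_1\lesssim d\Big(\tau+\int W^{1/2}g\,\varrho\mu\Big)\lesssim d\tau(1+I_2^{1/2})\lesssim d\tau(d+I_1)^{1/2}.$$
Both estimates follow. ∎

We will use Fourier series on an interval times the $(x_2,x_3)$-torus. A closed and coclosed form there has constant mean. The rest is a sum of modes
$$e^{\pm\nu x_1+i(nx_2+n'x_3)},\qquad n\in4\mathbb Z,\quad n'\in\mathbb Z,\quad\nu=\sqrt{n^2+n'^2}\ge1.$$
By closedness, the nonconstant part of $y_2$ contains only modes with $n\ne0$. For these, $\nu\ge4$.

**Proposition 8.** *If $d$ is large and $d^2\theta$ is small, then the four sheets of a blow-up sequence extend as graphs over $|x_1-a|\le d$. Their limits satisfy*
$$\|y^\gamma-\gamma b\|_{C^2(|x_1-a|\le2)}\lesssim d^2e^{-d}\lambda^2,\qquad\max_{x_1=a}|\nabla y_2^\gamma|\lesssim d^2e^{-4d}\lambda^2.\tag{11}$$

*Proof.* Consider a left piece over $K-2\le x_1\le a$. By Lemma 7 and (9), $s_1$ and $s_2-2c$ have $L^1$ norm $O(d^2\tau)$ there. By (10), $W$ has bounded integral on unit slabs. By Lemma 4, $h'$ and $h''$ stay within $\theta'$ of their model value.

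The mean value inequality now gives $|y|\le\Lambda B$ on the currents over $x_1\ge K-\frac32$, with $\Lambda$ absolute. So $u'^2-c$ and $u''^2-c$ have $L^1$ norm $O(d^2\tau)$ there. In particular, the rescaled region $|y_2|\le\frac12$ has limiting mass $O(d^2\tau)$.

By Lemma 5, the piece splits over $x_1\ge K-1$ according to the sign of $y_2$. Each part has degree one, so (G) applies. The limits are harmonic and lie within $O(d^2\tau)$ of the constants in $L^1$. The same bound therefore holds uniformly on $[K,a]$.

Applying this to all four pieces gives $|y^\gamma-\gamma b|\lesssim d^2\tau$ on $|x_1-a|\le d$. On $|x_1-a|\le2$, the nonconstant part of $y^\gamma$ is then $O(d^2e^{-d}\tau)$ in $C^2$. That of $y_2^\gamma$ is $O(d^2e^{-4d}\tau)$.

Let $b^\gamma$ be the mean of $y^\gamma$. An odd holomorphic function on a cylinder has mean zero. By Lemma 6(c), the first two components of $b^\gamma$ and $b^{\alpha\gamma}$ are therefore opposite. Their third components differ by $O(d^2e^{-d}\tau)$, because the limiting ranges of $h$ on the two boundary tori meet.

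Thus $b^{\alpha\gamma}=\alpha b^\gamma$ up to this error. The right end similarly gives $b^{\beta\gamma}=\beta b^\gamma$. Finally $b^1=b$ up to the same error, because the cycle passes through $q(B,b)$.

It follows that $\theta'\lesssim d^2e^{-d}(\theta'+\lambda^2)$. For large $d$ this gives $\tau\le2\lambda^2$, and (11) follows. ∎

For a good cycle, or a blow-up limit, define
$$A^\gamma=\operatorname*{mean}_{x_1=a}\big((-y_1^\gamma-iy_3^\gamma)e^{ix_3}\big),\qquad A=\tfrac12(A^1+A^\alpha),\qquad\bar h=\operatorname*{mean}_{x_1=a}\tfrac12(y_3^1+y_3^\alpha).$$

**Proposition 9.** *A blow-up limit satisfies*
$$A=\lambda^2e^{-d}\Big(\frac{ib_3}{2(b_1^2+b_3^2)}+O(d^4e^{-d})\Big).$$

*Proof.* Work at the right end, with the piece joining the sheets $1$ and $\beta$. There $w=\ell-x_1+ix_3$, $u=-y_1-iy_3$ and $h=y_2$. The boundary lies at $\operatorname{Re}w=a':=K'+d$. By (11) and Lemma 6(a), $\|g\|_{L^2}\lesssim d^2e^{-4d}\lambda^2$.

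Stokes' theorem in the variable $t=\cosh w$ gives
$$e^{-a'}\Big|\oint_{\operatorname{Re}w=a'}\Sigma\,dt\Big|\lesssim\int W^{1/2}g\,\varrho\mu\lesssim d^3e^{-4d}\lambda^2.$$
So on this circle the coefficient of $e^{-ix_3}$ in $\Sigma$ is $O(e^{-2d}\lambda^2)$. The same coefficient in $Q$ is $e^{-d}$. In $\langle s_2\rangle$ it is, by (11),
$$2(-b_1-ib_3)(A^1-A^\beta)+O(d^4e^{-2d}\lambda^2).$$

Since $\langle s_1\rangle$ is odd and holomorphic, its coefficients of $e^w$ and $e^{-w}$ are opposite. Hence $A^1+A^\beta=O(e^{-2d}\lambda^2)$. Combining these relations,
$$A^1=\frac{\lambda^2e^{-d}}{2(-b_1-ib_3)}+O(d^4e^{-2d}\lambda^2).$$
The other right piece gives the same formula for $A^\alpha$, with $b_1$ replaced by $-b_1$. Averaging the two proves the claim. ∎

Fix $d$ so large that the first bound in (11) is at most $\lambda^2/4$, and the error inside the bracket in Proposition 9 is at most $1/100$. Then fix $\theta$ sufficiently small. Neither choice depends on $K$.

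## 6. The fibres of a fibration are good

**Lemma 10.** *Let $T$ be large, let $L$ be good, and let $\tilde L$ be an SL cycle of class $F$. If either support contains the other, then $\tilde L=L$.*

*Proof.* By Almgren's theorem, each component of the regular part of $L$ is an SL cycle. It must meet $\{x_1=a\}$, since the regions containing the left and right parts of $L$ contain no SL cycle. So every component contains one of the four sheets, and $L$ has multiplicity one.

If $\operatorname{spt}\tilde L\supset\operatorname{spt}L$, equality of masses now gives $\tilde L=L$.

Suppose $\operatorname{spt}\tilde L\subset\operatorname{spt}L$. By constancy, $\tilde L$ is determined by its multiplicities $n_\gamma\ge0$ on the four sheets. Integrating a closed form $\chi(x_1)\,dx_1\wedge dx_2\wedge dx_3$ gives $\sum n_\gamma=4$. Applying (6) to each piece gives $n_\gamma=n_{\alpha\gamma}=n_{\beta\gamma}$. Hence every $n_\gamma$ equals 1. ∎

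**Proposition 11.** *Suppose $T$ is large and $M$ has an SL fibration of class $F$. Then for every $(B,b)\in\mathcal P$, the fibre through $q(B,b)$ is the support of a good cycle $L_{B,b}$, which depends continuously on $(B,b)$.*

*Proof.* First consider any SL cycles of class $F$ through $q(B,b)$, with $T\to\infty$ and $B$ bounded away from zero. We show that they converge smoothly to a flat torus.

Let $\varphi\ge0$ be even and supported in $0<|y_3|<2$. The form $\varphi(y_3)\,dy_3\wedge\operatorname{Im}(dz_1\wedge dz_2)$ is $\Gamma$-invariant and vanishes near the right singular curves. Using $\Psi$ in the left tubes, it extends to a closed form on $M$, with integral zero on $F$. As in (3), we get $\int\varphi|\nabla y_3|^2\to0$. The same holds for $y_2$.

On $\{0<|y_2|,|y_3|<2\}$, the tangent planes of any limit therefore contain $\partial_{x_2}$ and $\partial_{x_3}$. Being SL, they are tangent to the tori $\{y=\text{const}\}$. So the limit contains the flat torus through the limit point, and this torus accounts for all the mass.

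By Allard's theorem, our cycles eventually contain smooth tori converging to it. These tori have class $F$, so they have the full mass and equal the cycles. In particular, the cycles are good.

Combine this with Proposition 8, arguing by contradiction along a sequence $T\to\infty$. For large $T$ we obtain:

1. Every SL cycle of class $F$ through a point $q(1,b)$ is good.
2. Every good cycle consists of four graphs over $|x_1-a|\le2$, with $\|y^\gamma-\gamma b\|_{C^2}\le\theta/2$.

Fix such a $T$. For $p\in\mathcal P$, choose an SL cycle $L_p$ of class $F$ whose support is the fibre through $q(p)$. Let $p_i\to p$. A subsequence of $L_{p_i}$ converges to an SL cycle $\tilde L$ of class $F$. Continuity of the fibration gives $\operatorname{spt}\tilde L\subset\operatorname{spt}L_p$.

If all $L_{p_i}$ are good, then $\tilde L$ is good by statement 2. Lemma 10 gives $L_p=\tilde L$. So the set of good parameters is closed.

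If $L_p$ is good, Lemma 10 again gives $\tilde L=L_p$. Statement 2 and Allard's theorem show that $L_{p_i}$ satisfies (i) for large $i$. Its pieces converge to those of $L_p$. The integrals in (ii) are multiples of integer intersection numbers, so (ii) also holds for large $i$. So the set of good parameters is open.

This set is nonempty by statement 1, and $\mathcal P$ is connected. The same argument proves continuity. ∎

## 7. Two fibres cross

Take $B=\delta/\sqrt\theta$, so $\lambda=\sqrt\theta$. Constants may now depend on $d$ and $\theta$, but not on $R$. Recall that $k=4$ at the left end and $K=5R$.

**Lemma 12.** *Let $R$ be large. In a blow-up sequence, the left piece joining the sheets $1$ and $\alpha$ consists locally of two graphs over $|x_1-4R|\le1$. They converge in $C^2$ to*
$$\eta\pm\big(\operatorname{Re}(\lambda\sqrt Q\,dw)+\xi\big),$$
*where $\sqrt Q\sim e^{-2(w-K)}$. On this region, in $C^1$,*
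$$-\eta_1-i\eta_3=-i\bar h+Ae^{x_1-a-ix_3}+O(e^{-2R}),\qquad\eta_2=O(e^{-4R}),\tag{12}$$
$$\xi=\operatorname{Re}\big(He^{2(w-K)}dw\big)+O(e^{-\sqrt5R}).\tag{13}$$
*The constant $H$ satisfies $H=O(1)$ and $|\lambda\operatorname{Im}H+b_1|\le1/4$.*

*Proof.* By (9), Lemma 4 and harmonicity, $\eta$ is bounded on $1\le x_1\le a$. Its mean is $(0,0,\bar h)$. Fourier expansion gives (12): the rate-one mode growing to the right has coefficient $A$, and the modes decaying to the right are $O(e^{-4R})$.

Consider a unit slab at $x_1\in[1,K]$. By Lemma 7 and (10),
$$\int|\Sigma|\lesssim e^{3(K-x_1)},\qquad\int W\lesssim e^{4(K-x_1)},\qquad|Q|\asymp e^{4(K-x_1)}.$$
Using (9), we get
$$\int\big|\tfrac14(u'-u'')^2-\lambda^2Q\big|\lesssim e^{3(K-x_1)}.\tag{14}$$

The mean value inequality bounds $|y|$ on the currents by $CB|Q|^{1/2}$. When $K-x_1$ is large, (14) shows that $u',u''$ are relatively close to $\pm\lambda\sqrt Q$, one of each sign, outside a set of small measure.

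Apply Lemma 5 on small balls of fixed radius, in the direction $\sqrt Q$, with $B$ replaced by a small multiple of $B|Q|^{1/2}$. There is $R_0$, independent of $R$, such that the piece splits locally into two parts of degree one over $2\le x_1\le K-R_0$. Now (G) gives the graphs.

The remainder $\xi$ is closed and coclosed. By (14) and the bound on $h$, its $L^1$ norm on a unit slab is $O(e^{K-x_1})$. Both $\sqrt Q$ and $\xi$ change sign under $x_2\mapsto x_2+\pi/2$. So the modes of $\xi$ have $n\in2+4\mathbb Z$, and their rates are either 2 or at least $\sqrt5$.

The part of $\xi$ decaying to the right is $O(e^{K-2x_1})=O(e^{-3R})$ on $|x_1-4R|\le1$. The part growing to the right is $O(1)$ at $x_1=K-R_0-1$. This proves (13), with $H=O(1)$.

Finally, apply Lemma 6(e). At $x_1=a$, the mean of $\operatorname{Im}s_2$ differs from $-4b_1$ by at most $C\theta$, with $C$ absolute. At $x_1=4R$, the mean of $Q$ vanishes, so (12) and (13) give
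$$\operatorname{mean}s_2=4\lambda H+O(e^{-(\sqrt5-2)R}).$$
Comparing the two proves the last assertion. ∎

*Proof of Theorem 3.* Fix $R$ large, and suppose that fibrations exist along a sequence $T\to\infty$. Use Proposition 11 to compare the good cycles with parameters
$$b=(0,1,1)\qquad\text{and}\qquad b=(1,1,b_3),\quad0.9\le b_3\le1.1.$$
Their supports differ over $x_1=a$, so they are distinct fibres and are disjoint. Write $\Delta$ for the value on the second cycle minus the value on the first.

The function $\Delta\bar h-e^{-R-d}|\Delta A|$ is continuous in $b_3$. By (i), it is negative at $0.9$ and positive at $1.1$. For each $T$, choose $b_3$ so that
$$\Delta\bar h=e^{-R-d}|\Delta A|.$$
Pass to the blow-up limits of both sequences. Since $b_3/(1+b_3^2)\le\frac12$, Proposition 9 and Lemma 12 give
$$|\Delta A|\ge\lambda^2e^{-d}/5,\qquad|\Delta H|\ge1/(2\lambda).$$
These lower bounds do not depend on $R$.

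Subtract the two limiting graphs on the same branch of $\sqrt Q$. The terms in $\sqrt Q$ cancel. With $s=x_1-4R\in[-1,1]$, Lemma 12 gives, in $C^1$,
$$-\Delta y_1-i\Delta y_3=e^{-R-d}\big(\Delta A\,e^{s-ix_3}-i|\Delta A|\big)+O(e^{-2R}),$$
$$-\Delta y_2=e^{-2R}\operatorname{Im}\big(\Delta H\,e^{2s+2ix_2}\big)+O(e^{-\sqrt5R}).$$

Divide the first line by $e^{-R-d}|\Delta A|$ and the second by $e^{-2R}|\Delta H|$. Up to a $C^1$ error $O(e^{-(\sqrt5-2)R})$, the result is the map
$$(s,x_2,x_3)\longmapsto\big(e^{s-ix_3+i\phi_1}-i,\ \ e^{2s}\sin(2x_2+\phi_2)\big)\in\mathbb C\times\mathbb R,$$
where $\phi_1=\arg\Delta A$ and $\phi_2=\arg\Delta H$. This map has a nondegenerate zero at $s=0$, $x_2=-\phi_2/2$, $x_3=\phi_1-\pi/2$. Changing the phases only translates it.

So if $R$ was chosen large enough in terms of $d$ and $\theta$, the difference of the limiting graphs has a nondegenerate zero. By $C^1$ convergence, the two fibres intersect transversally for large $T$ in the sequence. This contradicts their disjointness, and proves Theorems 3 and 1. ∎
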